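\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\poly}{poly}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\Ppoly}{\mathsf{P/poly}}

\title{Hardness Plateaus:\\ The Dream XOR and Direct Product Lemmas\\
Fail Under Standard Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simulators reduce computational questions about independent samples to
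statistical ones, up to an additive error. The \emph{dream} versions of Yao's
XOR and direct product lemmas assert that this error is an artifact, and that
hardness keeps growing with the number of samples. We refute both. If discrete
logarithms are hard, there is an unpredictable predicate whose XOR over any
polynomial number of copies can be predicted with advantage $2^{-n^\alpha}$,
for an arbitrarily small constant $\alpha>0$. Under further standard
assumptions, there is a one-way function whose direct products can all be
inverted with that probability. If discrete logarithms are exponentially hard,
$2^{-n^\alpha}$ can be replaced by any negligible function. Earlier
counterexamples of this kind, due to Dodis, Jain, Moran and Wichs (2012) and
Badrinarayanan, Ishai, Khurana, Sahai and Wichs (2022), relied on ideal
obfuscation or on a nonstandard property of hash functions.

We also show that the XOR counterexample needs some assumption. If
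$\PP\subseteq\Ppoly$, then every function has a small simulator whose error on
$k$ samples decays exponentially in $k$, and the dream XOR lemma is true for
every predicate and every input distribution.
\end{abstract}

\section{Introduction}

Since Yao's work \cite{Yao82}, a guiding principle of pseudorandomness has been
that efficient observers experience computational uncertainty much as
unbounded observers experience statistical uncertainty. The regularity lemma of
Trevisan, Tulsiani and Vadhan \cite{TTV09} gives the principle a precise form:
any function $g$ has a \emph{simulator} $h$ of low complexity that small
circuits cannot tell apart from $g$. Marcussen, Putterman and Vadhan
\cite{MPV24} used simulators to show that the best efficient advantage in
distinguishing $\cD_0^{\otimes k}$ from $\cD_1^{\otimes k}$ is described by the
total variation distance between products of two proxy distributions. Dwork and
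Tankala \cite{DT25} removed the gap in circuit size from this description, using
\emph{supersimulators}, which fool circuits larger than themselves.

All of these results retain an additive error, and making it as small as $\eps$
costs at least $\poly(1/\eps)$ in circuit size. They therefore say nothing about
advantages far below the inverse of the circuit size. This paper asks whether
the principle is still true there.

The basic test case is the XOR lemma. For a distribution $\cD$ on $\bits^n$ and
a real-valued function $g$, let
\[
  \cor_s(g)=\max_A\Bigl|\E_{x\sim\cD}[A(x)g(x)]\Bigr|,
\]
where $A$ ranges over $\{\pm1\}$-valued circuits of size at most $s$. Write
$g^{\otimes k}(x_1,\dots,x_k)=\prod_i g(x_i)$, with inputs drawn from
$\cD^{\otimes k}$. For a predicate $f:\bits^n\to\{\pm1\}$, this is the XOR of
$k$ copies. Statistical advantages multiply under XOR, so they decay
exponentially in $k$. Yao's XOR lemma gives the same decay for circuits until the
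additive error takes over. For polynomial-size circuits it concludes only that
the advantage is negligible, and gives no rate.

Goldreich, Nisan and Wigderson \cite{GNW95} formulated a ``dream version'' of the
lemma, in which the additive error is a \emph{fixed} negligible function $\mu$,
such as $2^{-n}$. We study the following weak forms of this conjecture and of
its analogue for one-way functions, as in \cite{DJMW12,BIKSW22}. They assume
full hardness rather than mild hardness, and they allow any polynomial number of
copies. Call a sequence of predicates \emph{unpredictable} if its correlation
with every polynomial-size circuit family is negligible.

\begin{description}
\item[Dream XOR lemma for $\mu$.] For every unpredictable predicate $f$ there is
a polynomial $k$ such that every polynomial-size circuit family has correlation
less than $\mu$ with $f^{\otimes k}$, at all large lengths.
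\item[Dream direct product lemma for $\mu$.] For every one-way function $F$
there is a polynomial $k$ such that every polynomial-size circuit family inverts
$F^{\times k}(x_1,\dots,x_k)=(F(x_1),\dots,F(x_k))$ with probability less than
$\mu$, at all large lengths.
\end{description}
In both statements $\mu$ is evaluated at the input length of a single copy.

Our first counterexample needs only the discrete logarithm assumption. A
\emph{hard group family} is a sequence of groups $G_n$ of prime order $q_n$, with
$n$-bit elements and efficient multiplication, in which discrete logarithms
require circuits of size $n^{\omega(1)}$ (see Section~\ref{sec:background}).

\begin{theorem}[XOR Plateau]\label{thm:xor}
For every hard group family there are distributions $\cD_n$ on $\bits^n$,
predicates $f_n$, and a polynomial $p$ such that $(x,f_n(x))$ can be sampled by
polynomial-size circuits and:
\begin{enumerate}[(i)]
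\item $f_n$ is unpredictable under $\cD_n$;
\item for every polynomially bounded $k$ and all large $n$, we have
$\cor_{kp(n)}(f_n^{\otimes k})\ge 1/q_n$;
\item more generally, for every polynomial-size family
$h_n:\bits^n\to[-1,1]$, every polynomially bounded $k$ and all large $n$, we
have $\cor_{kp(n)}\bigl((f_n-h_n)^{\otimes k}\bigr)\ge 1/q_n$.
\end{enumerate}
\end{theorem}

The predicate is the parity of a short discrete logarithm. Let $\gamma$ generate
the group, and let $x=\gamma^a$, where $a$ is drawn from an interval $[0,B)$ with
$q_n/B$ slightly superpolynomial. When polynomially many samples are multiplied,
their exponents add without wrapping around. The XOR of all the parities is then
the parity of a \emph{single} discrete logarithm, which can be guessed and
checked.

One-way functions take more work. One guess must now produce a publicly
verifiable preimage for each of $k$ instances. At the same time, an adversary who
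holds one instance must gain nothing by inventing the other $k-1$. We achieve this
with witness-indistinguishable proofs and batch arguments.

\begin{theorem}[Direct Product Plateau]\label{thm:owf}
Assume the decisional linear assumption, the hardness of learning with errors,
and that unsatisfiability requires nondeterministic circuits of size
$n^{\omega(1)}$. Then for every hard group family there is a one-way function
$F_n$, computed by polynomial-size circuits, with the following property. For
every polynomially bounded $k$, some polynomial-size circuit family inverts
$F_n^{\times k}$ with probability at least $1/q_n$ for all large $n$.
\end{theorem}

The third assumption is the almost-everywhere form of
$\mathsf{coNP}\not\subseteq\mathsf{NP/poly}$. All the assumptions concern only
polynomial-size adversaries. Under stronger assumptions $F_n$ can be made
uniform (Theorem~\ref{thm:uniform}). Using small groups raises the height
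$1/q_n$ of the plateau.

\begin{corollary}\label{cor:dream}
Suppose a hard group family exists. Then the dream XOR lemma is false for
$\mu(n)=2^{-n^\alpha}$, for every $\alpha>0$. If discrete logarithms in the
family require size $2^{\Omega(n)}$, as is conjectured for elliptic curves, then
it is false for every negligible $\mu$. With the additional assumptions of
Theorem~\ref{thm:owf}, both conclusions also hold for the dream direct product
lemma.
\end{corollary}

\paragraph{Simulators With Multiplicative Error}
Unpredictable predicates exist unconditionally, by counting, so one might hope
to refute the dream XOR lemma with no assumption at all. Our last theorem shows
that this would prove a major circuit lower bound. If counting is easy, the
regularity lemma has a version in which errors multiply across samples.

\begin{theorem}[Multiplicative Simulators]\label{thm:pp}
Suppose $\PP\subseteq\Ppoly$. For all $s,k\in\N$, $\eta\in(0,1)$, distributions
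$\cD$ on $\bits^n$, and $g:\bits^n\to[-1,1]$, there is a simulator
$h:\bits^n\to[-1,1]$ of size $s'=\poly(n,s,k,1/\eta)$ such that:
\begin{enumerate}[(i)]
\item $\cor_s\bigl((g-h)^{\otimes j}\bigr)\le\eta^j$ for all $1\le j\le k$;
\item $\cor_s(g^{\otimes k})\le(\E|h|+\eta)^k\le(\cor_{s'}(g)+2\eta)^k$.
\end{enumerate}
Both conclusions hold unconditionally if the circuits of size $s'$ may use $\PP$
gates.
\end{theorem}

Neither $g$ nor $\cD$ needs to be efficient here. If $f$ has correlation at most
$1-1/p(n)$ with polynomial-size circuits for a polynomial $p$, then
$\eta=1/(4p(n))$ and $k=2np(n)$ give $\cor_s(f^{\otimes k})\le e^{-n}$ for every
polynomial $s$ and all large $n$. So the dream XOR lemma for $\mu(n)=2^{-n}$ is
true if $\PP\subseteq\Ppoly$ and false if discrete logarithms are hard. The same
dichotomy applies to simulators. By Theorem~\ref{thm:xor}(iii), if discrete
logarithms are hard then no polynomial-size simulator or supersimulator for
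$f_n$ satisfies Theorem~\ref{thm:pp}(i) with $\eta=1/2$, $k=2n$ and $s=kp(n)$.

\subsection{Summary of Contributions}

\begin{enumerate}[(1)]
\item We construct a predicate whose XOR stops getting harder, from the discrete
logarithm assumption alone. To our knowledge, no such predicate was known from a
standard assumption.
\item We construct a one-way function whose direct product stops getting harder.
To our knowledge, this too is the first construction from standard assumptions.
\item We prove an XOR lemma and a regularity lemma with no additive error,
relative to a counting oracle. Hence an unconditional version of (1) would imply
$\PP\not\subseteq\Ppoly$.
\end{enumerate}

The distribution in (1) is efficiently samplable but not uniform. For uniformly
random group elements we prove less: an unpredictable predicate can have XOR
correlation $2^{-k}$ (Theorem~\ref{thm:dense}). Whether a plateau can occur under
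the uniform distribution remains open. Our counterexamples also say nothing
about quantum adversaries, which can compute discrete logarithms.

\subsection{Related Work}

\paragraph{Counterexamples to Amplification}
Rudich observed that the dream XOR lemma fails relative to an oracle (see
\cite{GNW95}). Dodis, Jain, Moran and Wichs \cite{DJMW12} gave plateaus for
signatures and for one-way functions. Their one-way function rests on
\emph{extended second-preimage resistance}, a nonstandard assumption introduced
for that purpose. We follow their strategy of making one short guess break all
copies, and of passing from a hard relation to a one-way function.
Badrinarayanan, Ishai, Khurana, Sahai and Wichs \cite{BIKSW22} gave two plateaus
for XOR. One uses ideal obfuscation. The other uses public-coin differing-inputs
obfuscation together with the assumption of \cite{DJMW12}.

Viola \cite{Vio26} recently refuted the dream XOR lemma as literally stated in
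\cite{GNW95}, where correlation $\eps$ is required to decay at the rate
$\eps^k$. The statement we refute is weaker, since it asks only that the
correlation eventually drop below $\mu$. By Theorem~\ref{thm:pp}, no
unconditional counterexample can refute it without separating $\PP$ from
$\Ppoly$.

\paragraph{Reductions With Oracles}
Black-box proofs of hardness amplification must compute majorities on about
$1/\eps$ bits \cite{SV10}. Nondeterministic reductions can reach exponentially
small success probabilities for functions with many output bits
\cite{TV00,Dru13}, but black-box reductions in the polynomial hierarchy cannot do
the same for the advantage of a predicate \cite{AASY16}. Theorem~\ref{thm:pp}
shows that a counting oracle suffices for the XOR itself. Its proof singles out
one coordinate, as Levin's proof of the XOR lemma does \cite{Lev87}, but it
tracks the second moment of an empirical average. The recent preprint
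\cite{Pre26} obtains strong direct product hardness from obfuscation and
nondeterministic hardness. Positive results for specially chosen problems are
compatible with Theorem~\ref{thm:owf}, which concerns amplification of an
arbitrary one-way function.

\paragraph{Cryptographic Tools}
The hardness of individual bits of discrete logarithms goes back to Blum and
Micali \cite{BM84}, and the pseudorandomness of short exponents to
\cite{PS98,Gen00,KK04}. Lemmas~\ref{lem:parity} and~\ref{lem:short} are versions
of these known facts, proved here for completeness. Adding small numbers in the
exponent, with proofs that none is out of range, is familiar from electronic
voting \cite{CGS97}. The idea of replacing a trusted setup by an unsatisfiable
formula that is hard to refute is due to Kuykendall and Zhandry \cite{KZ20} and
Ilango \cite{Ila25}; Lemma~\ref{lem:formula} is an instance of their method. The
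induction with two batch arguments in Lemma~\ref{lem:sound} follows work on
delegation \cite{CJJ21,KVZ21,KLVW23}.

\subsection{Paper Organization}
Section~\ref{sec:background} fixes notation and states the cryptographic tools.
Section~\ref{sec:xor} proves Theorem~\ref{thm:xor}. Section~\ref{sec:owf} proves
Theorem~\ref{thm:owf} and Corollary~\ref{cor:dream}. Section~\ref{sec:pp}, which
does not depend on the previous two, proves Theorem~\ref{thm:pp}.

\section{Mathematical Background}\label{sec:background}

Adversaries are nonuniform circuits. Two sequences of distributions are
\emph{indistinguishable} if every polynomial-size circuit family distinguishes
them with negligible advantage. A function is \emph{superpolynomial} if it
exceeds each polynomial for all large $n$. We often drop the subscript $n$ and
ignore finitely many lengths. The notation $a\sim[0,M)$ means that $a$ is a
uniformly random integer in that interval. Circuits output real values in binary,
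logarithms are base two, and $\sgn(0)=1$.

\paragraph{Groups}
A \emph{group family} is a sequence of groups $G_n$ of odd prime order $q_n$,
with generators $\gamma_n$. Each element has a unique $n$-bit encoding, so
$q_n\le2^n$, and multiplication has polynomial-size circuits. For real $M>0$, let
$L(M)$ be the size of the smallest circuit that maps $\gamma^u$ to $u$ for all
integers $0\le u<\min(M,q)$. The family is \emph{hard} if $L(q)$ is
superpolynomial. This is the discrete logarithm assumption in its fixed-group
form, where the circuit may depend on the group. In generic groups, even
algorithms with such advice need resources $q^{\Omega(1)}$ \cite{CK18}.

The function $L$ is nondecreasing. There is a polynomial $p_0$ such that
$L(1)\le p_0(n)$ and
\begin{equation}\label{eq:scale}
  L(RM)\le R\,\bigl(L(M)+p_0(n)\bigr)\qquad\text{for all integers }R\ge1.
\end{equation}
To see this, shift the input by $\gamma^{-j\lceil M\rceil}$ for each $0\le j<R$,
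run the circuit for the short interval, and check each candidate by
exponentiation.

\paragraph{Witness-Indistinguishable Proofs}
A \emph{non-interactive witness-indistinguishable proof} (NIWI) consists of a
randomized prover and a deterministic verifier, both polynomial-time, with no
setup. Given $1^n$, a circuit $C$, and a satisfying assignment, the prover
outputs a proof that the verifier accepts. The verifier accepts no proof for an
unsatisfiable circuit. For every polynomial-size sequence of circuits, each with
two satisfying assignments, the proofs generated from the two assignments are
indistinguishable.

\begin{theorem}[\cite{GOS12}]\label{thm:niwi}
NIWIs exist under the decisional linear assumption in bilinear groups.
\end{theorem}

\paragraph{Hash Trees and Batch Arguments}
Let $H_\kappa:\bits^{2n}\to\bits^n$ be a collision-resistant hash function with
random key $\kappa$. A hash tree of depth $d$ maps $2^d$ strings of length $n$ to
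an $n$-bit root. Each position has an \emph{opening} of length $O(nd)$. Openings
of one position to two different values, under the same root and depth, yield a
collision.

A \emph{somewhere extractable batch argument} proves that for a circuit $S$ of
size $t$ and every $i\in[m]$, there is a witness $\omega_i$ with
$S(i,\omega_i)=1$. Its setup algorithm receives $n$, $t$, $m\le2^n$ and an index
$i^*\in[m]$, and outputs a reference string and a trapdoor. The prover runs in
time $\poly(n,t,m)$. The proof length, and the running times of the setup, the
deterministic verifier and an \emph{extractor} that holds the trapdoor, are
$\poly(n,t,\log m)$. For all polynomially bounded $t,m$ and all sequences of
indices, we require:
\begin{itemize}
\item \textbf{(completeness)} for any circuit and valid witnesses, the honest
proof is accepted except with negligible probability;
\item \textbf{(index hiding)} reference strings for different indices are
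indistinguishable;
\item \textbf{(extraction)} a polynomial-size adversary, given the reference
string, has negligible probability of producing a circuit $S$ and an accepted
proof for which the extractor's output $\omega$ has $S(i^*,\omega)\ne1$.
\end{itemize}

\begin{theorem}[\cite{CJJ21}; see also \cite{KLVW23}]\label{thm:barg}
Somewhere extractable batch arguments exist if learning with errors is hard.
\end{theorem}

The same assumption gives collision-resistant hash functions. We use the
decisional linear and learning with errors assumptions only through these three
primitives.

\section{A Plateau for the XOR Lemma}\label{sec:xor}

Fix a hard group family. We first collect three facts about short exponents and
then analyze the XOR.

\subsection{Short Exponents}

\begin{lemma}\label{lem:parity}
Let $M$ be a positive integer. If a $\{\pm1\}$-valued circuit $T$ of size $s$
satisfies $|\E_{a\sim[0,M)}[(-1)^aT(\gamma^a)]|\ge\eps$, then
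$L(M)\le\poly(n,s,1/\eps)$.
\end{lemma}

\begin{proof}
Negating $T$ if necessary, assume that the expectation is positive. Let $u$ be an
integer with $0\le u<\min(\eps M/4,q)$. The integers $a$ and $u+a$ are at total
variation distance $u/M\le\eps/4$, so
\[
  (-1)^u\E_a\bigl[(-1)^aT(\gamma^u\gamma^a)\bigr]
  =\E_a\bigl[(-1)^{u+a}T(\gamma^{u+a})\bigr]\ge\eps/2 .
\]
There are at most $2^n$ such $u$. By Hoeffding's inequality and a union bound,
there is a list of $O(n/\eps^2)$ values of $a$ on which the average of
$(-1)^aT(\gamma^u\gamma^a)$ has sign $(-1)^u$ for all of them. Hardwiring the
pairs $(\gamma^a,(-1)^a)$ gives a circuit that computes $b=u\bmod2$ from
$\gamma^u$. We can then compute
$\gamma^{(u-b)/2}=(\gamma^u\gamma^{-b})^{(q+1)/2}$, whose exponent is in the same
range. Repeating $n$ times recovers $u$. Thus
$L(\eps M/4)\le\poly(n,s,1/\eps)$, and \eqref{eq:scale} with
$R=\lceil4/\eps\rceil$ finishes the proof.
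\end{proof}

\begin{lemma}\label{lem:short}
Let $B=B(n)$ be a positive integer with $L(B)$ superpolynomial. Then $\gamma^a$,
for $a\sim[0,B)$, is indistinguishable from a uniform element of $G$.
\end{lemma}

\begin{proof}
For $0\le j\le2n$, let $Y_j=\gamma^{a/2^j}$ with $a\sim[0,2^jB)$, where division
is modulo $q$. Then $Y_0$ is the given distribution and $Y_{2n}$ is
$2^{-n}$-close to uniform. Conditioned on $a$ being even, $Y_{j+1}$ is
distributed as $Y_j$. Hence, for any $\{\pm1\}$-valued $T$,
\[
  \E T(Y_j)-\E T(Y_{j+1})
  =\E_{a\sim[0,2^{j+1}B)}\Bigl[(-1)^aT\bigl((\gamma^a)^{1/2^{j+1}}\bigr)\Bigr].
\]
Since $L(2^{j+1}B)\ge L(B)$, Lemma~\ref{lem:parity} shows that the right side is
negligible for polynomial-size $T$, uniformly in $j$. Sum over $j$.
\end{proof}

The next lemma finds an interval that is hard, yet leaves room to add
superpolynomially many exponents. Its last conclusion says that the interval is
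not too hard, which will matter in Section~\ref{sec:owf}.

\begin{lemma}\label{lem:choose}
For every superpolynomial $\Lambda=\Lambda(n)$ there are powers of two $K,B$ such
that $K$ and $L(B)$ are superpolynomial and, for all large $n$,
\[
  4K^2B<q,\qquad K\le\Lambda,\qquad L(4K^2B)\le\Lambda .
\]
\end{lemma}

\begin{proof}
Let $K$ be the largest power of two with $K^4\le\min(\Lambda,L(q)-1)$. It is
superpolynomial. Let $B$ be the smallest power of two with $L(B)\ge K$. For large
$n$ we have $K>\max(p_0(n),20)$. So $B\ge2$, and \eqref{eq:scale} gives
$L(B)\le2(K+p_0(n))\le4K$. Applying \eqref{eq:scale} again,
$L(4K^2B)\le20K^3\le K^4$. This is at most $\Lambda$. It is also less than
$L(q)$, which forces $4K^2B<q$.
\end{proof}

\subsection{Predicting the XOR}

For an integer $w$, let $T_w(x_1,\dots,x_k)$ be the indicator of the event
$x_1\cdots x_k=\gamma^w$. It is the average of the two $\{\pm1\}$-valued functions
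$2T_w-1$ and $1$. Both have size at most $kp(n)$ for a fixed polynomial $p$. Thus,
for every real-valued $\varphi$ and every input distribution on $G$,
\begin{equation}\label{eq:test}
  \cor_{kp(n)}(\varphi^{\otimes k})\ge\max_w\bigl|\E[T_w\,\varphi^{\otimes k}]\bigr|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:xor}]
Take $K,B$ from Lemma~\ref{lem:choose} with $\Lambda=2^n$. Let $\cD$ be the
distribution of $\gamma^a$ for $a\sim[0,B)$. Set $f(\gamma^a)=(-1)^a$ for
$0\le a<q$, and $f=1$ on strings outside $G$. Part (i) follows from
Lemma~\ref{lem:parity}, since $L(B)$ is superpolynomial.

Part (ii) is the case $h=0$ of part (iii), so let $\varphi=f-h$. For large $n$ we
have $2k\le K$. If $x_i=\gamma^{a_i}$ with $0\le a_i<B$, then
$\sum_ia_i<kB<q$. So exactly one $w\in[0,kB)$ has $T_w(x)=1$, namely
$w=\sum_ia_i$. On the support of $\cD^{\otimes k}$ we therefore have
$f^{\otimes k}=\sum_{w=0}^{kB-1}(-1)^wT_w$. Multiply by $\varphi^{\otimes k}$ and
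take expectations:
\[
  \sum_{w=0}^{kB-1}(-1)^w\,\E[T_w\,\varphi^{\otimes k}]
  =(\E[f\varphi])^k=(1-\E[fh])^k .
\]
The function $h$ is the average of $\sgn(h-\theta)$ over uniform
$\theta\in[-1,1]$, so $|\E[fh]|$ is negligible by part (i). The right side is thus
at least $1/2$ for large $n$. Some term on the left has absolute value at least
$1/(2kB)\ge1/q$, and \eqref{eq:test} applies.
\end{proof}

The proof used only that $q/B$ and $L(B)$ are superpolynomial. So the sampler can
be made uniform whenever the groups are uniformly generated and $L(q)\ge K^2$ for
some efficiently computable superpolynomial integer $K$: take $B$ to be the
largest power of two below $q/K$ and apply \eqref{eq:scale}.

For uniform group elements the exponents do wrap around, but a Fourier character
still retains a constant fraction of each parity.

\begin{theorem}\label{thm:dense}
Under the uniform distribution on $G$, the same predicate $f$ is unpredictable,
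and $\cor_{kp(n)}(f^{\otimes k})\ge(2/\pi)^k/q$ for all $k$. In particular, this
correlation is at least $2^{-k}$ when $k\ge3\log q$.
\end{theorem}

\begin{proof}
Unpredictability is Lemma~\ref{lem:parity} with $M=q$. Since $q$ is odd,
$\chi(\gamma^a)=(-e^{i\pi/q})^a$ is a character of $G$, and
\[
  |\E[f\chi]|=\frac1q\Bigl|\sum_{a=0}^{q-1}e^{i\pi a/q}\Bigr|
  =\frac1{q\sin(\pi/2q)}\ge\frac2\pi .
\]
Now $\sum_{w=0}^{q-1}\chi(\gamma^w)\E[T_wf^{\otimes k}]=(\E[f\chi])^k$, so
\eqref{eq:test} gives the bound. The last claim holds because $(4/\pi)^3>2$.
\end{proof}

\section{A Plateau for One-Way Functions}\label{sec:owf}

We would like an instance to be a group element $y=\gamma^a$ with $a$ short. A
solution would be a list of further instances, together with the short logarithm
$w$ of the product of $y$ with all of them. Then one correct guess of $w$ would
solve $k$ instances at once.

This has two defects. First, an adversary can put $\gamma^w/y$ on the list. We
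prevent this by attaching to every instance a proof that its exponent is
nonnegative and bounded. Exponents can then only grow along the list, so an
instance with a somewhat larger exponent has no solution, although it looks like
an ordinary instance. These proofs cannot use a common reference string, because
a nonuniform adversary could know its trapdoor. Second, the length of a solution
must not grow with $k$. We fix this by compressing the list with batch arguments,
under keys that belong to the instance being solved.

\paragraph{Parameters}
The construction below applies batch arguments to a \emph{step circuit}. Its size
is bounded by a polynomial $t(n)$ that does not depend on the choices made from
here on, and we pad it to this size. For every constant $c$ and all large $n$,
circuits of size $n^c$ break collision resistance, index hiding or extraction with
advantage at most $n^{-c}$, for all $m\le n^c$ and all indices. Otherwise the
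violations would form a polynomial-size attack. Letting $c$ grow slowly with $n$,
we obtain a superpolynomial $\Lambda$ such that, for all large $n$:
\begin{itemize}
\item[$(\star)$] for all $m\le\Lambda$ and all indices, circuits of size
$\Lambda^2$ break collision resistance, index hiding or extraction with advantage
at most $\Lambda^{-2}$.
\end{itemize}
Take $K,B$ from Lemma~\ref{lem:choose} for this $\Lambda$, and set $R=2KB$.

\subsection{Range Proofs Without Setup}

Let $\psi$ be a Boolean formula described by $n$ bits. For $y\in\bits^n$, let
$C_y^\psi$ be the circuit that accepts a pair $(a,v)$ if
\[
  \bigl(0\le a<R\ \text{ and }\ y=\gamma^a\bigr)\quad\text{or}\quad\psi(v)=1 .
\]
A \emph{range proof} for $y$ is an accepted NIWI proof for $C_y^\psi$. If $\psi$
is unsatisfiable, only the elements $\gamma^a$ with $0\le a<R$ have range proofs.

For $b\in\bits$, define a distribution $\cP_b^\psi$ on pairs $(y,\pi)$ as follows.
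Draw $a\sim[0,B)$, set $y=\gamma^{bKB+a}$, and generate a range proof $\pi$ using
the exponent $bKB+a$ as the witness.

\begin{lemma}\label{lem:formula}
There are unsatisfiable formulas $\psi=\psi_n$ for which $\cP_0^\psi$ and
$\cP_1^\psi$ are indistinguishable.
\end{lemma}

\begin{proof}
Fix $c\in\N$. Let $\Delta_c(\psi)$ be the largest advantage with which a circuit
of size $n^c$ distinguishes $\cP_0^\psi$ from $\cP_1^\psi$.

We first claim that the maximum of $\Delta_c(\psi)$ over \emph{satisfiable} $\psi$
is negligible. For each $n$, take a maximizing formula and a satisfying assignment
$v$. By witness indistinguishability, applied to the worst value of $a$, each
$\cP_b^\psi$ is indistinguishable from the variant in which $\pi$ is generated
from $v$. In these variants, $\pi$ is computed from $y$ by the same small
randomized circuit. Both distributions of $y$ are indistinguishable from uniform,
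by Lemma~\ref{lem:short} and the shift invariance of the uniform distribution.
This proves the claim.

Next, we claim that for all large $n$ some \emph{unsatisfiable} $\psi$ has
$\Delta_c(\psi)<n^{-c}$. If not, then for infinitely many $n$ every unsatisfiable
$\psi$ has $\Delta_c(\psi)\ge n^{-c}$, while every satisfiable $\psi$ has
$\Delta_c(\psi)\le n^{-c}/3$. There are $2^{\poly(n)}$ pairs $(\psi,T)$ with $T$ a
circuit of size $n^c$. By Hoeffding's inequality and a union bound, one fixed list
of $\poly(n)$ random strings for the samplers estimates the advantage of $T$ on
$(\cP_0^\psi,\cP_1^\psi)$ to within $n^{-c}/4$, for all these pairs at once.
Consider the nondeterministic circuit that, on input $\psi$, guesses $T$ and
accepts if the estimate is at least $\frac23n^{-c}$. It has polynomial size and
decides unsatisfiability at infinitely many lengths, contrary to assumption.

Finally, choose $n_1<n_2<\cdots$ so that the second claim holds for $c$ whenever
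$n\ge n_c$. For $n_c\le n<n_{c+1}$, let $\psi_n$ be the formula that it provides
for $c$.
\end{proof}

Fix these formulas and drop the superscript $\psi$.

\subsection{A Hard Relation With Short Solutions}

For $b\in\bits$, an \emph{instance} $I\sim\cI_b$ has the following independent
parts:
\begin{itemize}
\item a pair $(y,\pi)\sim\cP_b$;
\item a hash key $\kappa$;
\item for each $0\le\ell\le\log K$, two reference strings
$\mathsf{crs}_{\ell,0},\mathsf{crs}_{\ell,1}$ for batches of size $2^\ell$, both
generated with index $1$.
\end{itemize}

Given $y$, $\kappa$, a level $\ell$, an integer $w$ and a root $\rho$, the
\emph{step circuit} $S$ takes an index $i\in[2^\ell]$ and a witness
$\omega=(z,z',o,o',y',\pi')$. It accepts if:
\begin{enumerate}[(a)]
\item $o$ and $o'$ open positions $i-1$ and $i$ to $z$ and $z'$, in a hash tree
with key $\kappa$, depth $\ell+1$ and root $\rho$ (positions are numbered from
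$0$);
\item $\pi'$ is a range proof for $y'$, and $z'=zy'$;
\item $z=y$ if $i=1$, and $z'=\gamma^w$ if $i=2^\ell$.
\end{enumerate}
A \emph{solution} for $I$ is a tuple $\sigma=(\ell,w,\rho,\Pi_0,\Pi_1)$ such that
$0\le\ell\le\log K$, $0\le w<KB$, and each $\Pi_e$ is an accepted batch proof for
$S$ under $\mathsf{crs}_{\ell,e}$. Since $K<2^n$, instances and solutions can be
padded to a fixed polynomial length, and solutions can be checked in polynomial
size.

\begin{lemma}\label{lem:sound}
Every polynomial-size adversary finds a solution for $I\sim\cI_1$ with negligible
probability.
\end{lemma}

\begin{proof}
Let $\eps$ be the success probability. There are at most $n$ levels, so for some
$\ell$ the adversary outputs a solution of level $\ell$ with probability at least
$\eps/n$. Put $m=2^\ell$ and $\delta=\Lambda^{-2}$.

For $0\le i\le m$, call a string \emph{$i$-good} if it equals $\gamma^u$ for an
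integer $u$ with $KB\le u<(i+1)R$. Note that $(m+1)R\le4K^2B<q$. This gives four
facts.
\begin{enumerate}[(1)]
\item The element $y$ of the instance is $0$-good.
\item If $z$ is $(i-1)$-good and $y'$ has a range proof, then $zy'$ is $i$-good.
Here we use that $\psi$ is unsatisfiable.
\item If $0\le w<KB$, then $\gamma^w$ is not $m$-good.
\item Being $i$-good can be tested in size $L(4K^2B)+\poly(n)\le\Lambda+\poly(n)$,
by computing a candidate logarithm and checking it.
\end{enumerate}

For $i\in[m]$, define experiment $i$ by running the adversary on an instance in
which $\mathsf{crs}_{\ell,\,i\bmod2}$ has index $i$ and the other string of level
$\ell$ has index $\max(i-1,1)$. Experiment $1$ is the real one. In any experiment
where $\mathsf{crs}_{\ell,\,i\bmod2}$ has index $i$, let $\omega_i$ be the witness
extracted from $\Pi_{i\bmod2}$. Let $E_i$ be the event that the adversary outputs
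a solution of level $\ell$ and the entry $z'$ of $\omega_i$ is $i$-good. Let $p_i$
be the probability of $E_i$ in experiment $i$. By (4), all the reductions below
have size $\Lambda+\poly(n)\le\Lambda^2$, so $(\star)$ applies to them.

By extraction and facts (1) and (2), we have $p_1\ge\eps/n-\delta$. By extraction
and fact (3), we have $p_m\le\delta$.

Experiments $i$ and $i+1$ differ only in the index of
$\mathsf{crs}_{\ell,\,(i+1)\bmod2}$, and $E_i$ can be tested without the trapdoor
of that string. By index hiding, $E_i$ has probability at least $p_i-\delta$ in
experiment $i+1$. In that experiment both $\omega_i$ and $\omega_{i+1}$ can be
extracted. The probability that the adversary outputs a solution of level $\ell$
and one of them fails to satisfy $S$ is at most $2\delta$. If both satisfy $S$,
then both open position $i$ under the root $\rho$. By collision resistance, they
open it to different values with probability at most $\delta$. Outside these
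events, $E_i$ implies that the entry $z$ of $\omega_{i+1}$ is $i$-good, and then
$E_{i+1}$ holds by (2). Therefore $p_{i+1}\ge p_i-4\delta$.

Combining the inequalities gives $\eps/n\le4m\delta\le4/\Lambda$, so $\eps$ is
negligible.
\end{proof}

\begin{lemma}\label{lem:attack}
For every polynomially bounded $k$, a polynomial-size circuit finds solutions for
all of $k$ independent instances from $\cI_0$ with probability at least
$(1-o(1))/(kB)$. This holds for any choice of $\psi$.
\end{lemma}

\begin{proof}
Let the instances contain the pairs $(y_j,\pi_j)$, where $y_j=\gamma^{a_j}$. Let
$\ell\ge0$ be minimal with $2^\ell+1\ge k$. For large $n$ we have
$2^\ell\le2k\le K$. Extend the list of pairs to length $2^\ell+1$ by appending
copies of $\gamma^0$ with a range proof. Guess $w\sim[0,kB)$. The guess equals
$\sum_ja_j$ with probability exactly $1/(kB)$, and this event is independent of
the instances.

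Suppose the guess is correct. To solve instance $j$, start from $z_0=y_j$ and
multiply in the other $2^\ell$ elements of the list one at a time. This gives
$z_0,z_1,\dots,z_{2^\ell}=\gamma^w$. Pad this sequence with zero strings and hash
it under the key of instance $j$, obtaining a root $\rho$. The openings, together
with the public range proofs, are witnesses for every index of the step circuit.
Run the batch prover under the two level-$\ell$ reference strings of instance $j$.
The circuit and its witnesses are independent of these strings. So, by
completeness and a union bound, all $2k$ proofs are accepted with probability
$1-o(1)$. Fixing the best guess and coins gives a deterministic circuit.
\end{proof}

\subsection{The One-Way Function}

\begin{proof}[Proof of Theorem~\ref{thm:owf}]
Let $\mathsf{Samp}(r)$ sample $\cI_0$ using coins $r$. For a string $e\in\bits^n$,
define
\[
  F(r,I,\sigma,e)=
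  \begin{cases}
    I&\text{if $e=0^n$ and $\sigma$ is a solution for $I$,}\\
    \mathsf{Samp}(r)&\text{otherwise.}
  \end{cases}
\]

We first show that $F$ is one-way. On a uniform input, its output is
$2^{-n}$-close to $\cI_0$. By Lemma~\ref{lem:formula}, $\cI_0$ is
indistinguishable from $\cI_1$. Success in finding a preimage can be checked
efficiently, so it is enough to bound the success probability on $I\sim\cI_1$.
The exponent of $y$ in such an instance lies in $[KB,KB+B)$, so $I$ is not in the
image of $\mathsf{Samp}$. Every preimage of $I$ therefore contains a solution for
$I$, and Lemma~\ref{lem:sound} applies.

To invert $F^{\times k}$ on $(I_1,\dots,I_k)$, compute solutions $\sigma_j$ by
Lemma~\ref{lem:attack} and output the tuples $(0\cdots0,I_j,\sigma_j,0^n)$. With
probability at least $1-k2^{-n}$, none of the $k$ random inputs has $e=0^n$.
Conditioned on this, the $I_j$ are independent samples from $\cI_0$. The attack
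thus succeeds with probability at least $(1-o(1))/(kB)$, which exceeds $1/q$ for
large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dream}]
For $\lambda(n)\le n$, consider the family $G_{\lambda(n)}$, with elements padded
to $n$ bits. Its orders are at most $2^{\lambda(n)}$. For $0<\alpha\le1$, the
choice $\lambda(n)=\lfloor n^\alpha\rfloor$ gives a hard family. If the original
family requires size $2^{\Omega(n)}$, then so does any choice with
$\lambda(n)=\omega(\log n)$ give a hard family. This includes
$\lambda(n)=\min(n,\lfloor\log(1/\mu(n))\rfloor)$ for every negligible $\mu$.
Theorem~\ref{thm:xor} now gives the claims about XOR.

For direct products, the input length of $F_n$ can be padded to a polynomial
$N(n)\ge n$ that does not depend on $\lambda$. The first claim follows from
$2^{-n^\alpha}\ge2^{-N(n)^\alpha}$. For the second, define $\lambda$ using the
negligible function $\mu(N(n))$.
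\end{proof}

Apart from the group, the only advice in $F_n$ is $(K,B,\psi)$. We can remove it
by assuming explicit security bounds and moving the nondeterministic assumption to
exponential time. The new assumption is a Merlin--Arthur, almost-everywhere form
of $\mathsf{NE}\ne\mathsf{coNE}$.

\begin{theorem}[Uniform Version]\label{thm:uniform}
Suppose that NIWIs exist, that the groups $G_n$ with their orders, generators and
multiplication circuits can be generated in deterministic polynomial time, and
that for some $\delta>0$ we have $L(q)\ge2^{n^\delta}$ and $(\star)$ holds with
$\Lambda=2^{n^\delta}$. Suppose also that some language $U\in\mathsf{coNE}$ has no
Merlin--Arthur protocol that runs in time $2^{O(d)}$ and is complete and sound at
infinitely many input lengths $d$. Then for every $\alpha>0$,
Theorem~\ref{thm:owf} holds with a polynomial-time computable $F$ and with
$2^{-n^\alpha}$ in place of $1/q_n$.
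\end{theorem}

\begin{proof}
We may take $\delta$ rational. Fix a small rational $0<\beta\le\min(\alpha,\delta)/2$
and use the group $G_\lambda$ with $\lambda=\lfloor n^\beta\rfloor$. Let
$K=2^{\lfloor\lambda^\delta/4\rfloor}$, and let $B$ be the largest power of two
with $4K^2B<q$. Then $K$ is superpolynomial, and so is
$L(B)\ge L(q)/(8K^2)-p_0(n)$. Also $K$ and $L(q)$ are at most
$2^\lambda\poly(n)\le\Lambda$. So these explicit parameters satisfy the
conclusions of Lemma~\ref{lem:choose}.

Let $d=\lfloor\beta\log n\rfloor$. If $\beta$ is small enough, the Cook--Levin
theorem maps each $u\in\bits^d$, in time $\poly(n)$, to an $n$-bit formula
$\psi_u$ that is unsatisfiable exactly when $u\in U$. Fix $c$, and consider the
following protocol on input $u$. Merlin sends an integer $n$ with
$\lfloor\beta\log n\rfloor=d$ and a circuit $T$ of size $n^c$. Arthur estimates
the advantage of $T$ on $(\cP_0^{\psi_u},\cP_1^{\psi_u})$ and accepts if the
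estimate is at least $\frac23n^{-c}$. The protocol takes time $2^{O(d)}$. By the
first claim in the proof of Lemma~\ref{lem:formula}, it is sound for all large
$d$. It must therefore fail to be complete for all large $d$. Hence, for all large
$n$, some unsatisfiable $\psi_u$ has $\Delta_c(\psi_u)<n^{-c}$. Letting $c$ grow
as before, Lemma~\ref{lem:formula} holds with each $\psi_n$ among the $\psi_u$.

Let $F$ apply the functions built from all $2^d\le n^\beta$ formulas $\psi_u$ to
independent inputs. It is computable in polynomial time, and it is one-way because
one of its components is. Lemma~\ref{lem:attack} applies to every component.
Attacking them independently inverts $F^{\times k}$ with probability at least
$q^{-2^d}\ge2^{-n^{2\beta}}\ge2^{-n^\alpha}$.
\end{proof}

\section{Multiplicative Simulators From Counting}\label{sec:pp}

A \emph{counting gate} receives the description of a $\{\pm1\}$-valued circuit $Q$
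and an integer $\theta$, and decides whether $\sum_uQ(u)\ge\theta$. It contributes
its fan-in to the size of a circuit. This decision problem is in $\PP$. So if
$\PP\subseteq\Ppoly$, counting gates can be removed at polynomial cost, and it
suffices to prove the unconditional form of Theorem~\ref{thm:pp}.

\subsection{From Many Samples to One}

To exploit an advantage $\eps$, the usual proofs of the XOR lemma hardwire
$\poly(1/\eps)$ labeled samples. A counting gate cannot replace this advice, since
the labels may be arbitrarily complex. We instead hardwire a few samples for each
coordinate and sum over the exponentially many ways of combining them. The
resulting estimate can have a large variance, but the way its second moment
changes from one coordinate to the next is enough to find a predictor.

\begin{lemma}\label{lem:core}
Let $\cD$ be any distribution on $\bits^n$, let $\varphi:\bits^n\to[-1,1]$, and
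let $\beta\in(0,1]$. If $\cor_s(\varphi^{\otimes k})\ge\beta^k$, then some
$\{\pm1\}$-valued circuit $T$ of size $\poly(n,s,k,1/\beta)$, with one counting
gate, satisfies $|\E[T\varphi]|\ge\beta^2/8$.
\end{lemma}

\begin{proof}
Let $A$ be a circuit of size $s$ with $|\E[A\varphi^{\otimes k}]|\ge\beta^k$. Let
$r$ be the power of two with $2/\beta^2\le r<4/\beta^2$. For $i\in[k]$ and
$t\in[r]$, draw independent pairs $(X_{i,t},b_{i,t})$, where $X_{i,t}\sim\cD$ and
$b_{i,t}\in\{\pm1\}$ has conditional mean $\varphi(X_{i,t})$. For $0\le j\le k$,
define
\[
  V_j(x_{j+1},\dots,x_k)=\frac1{r^j}\sum_{t_1,\dots,t_j\in[r]}
  b_{1,t_1}\cdots b_{j,t_j}\,A(X_{1,t_1},\dots,X_{j,t_j},x_{j+1},\dots,x_k).
\]
Let $\Phi_j=\E[V_j^2]$, where the expectation is over the pairs and over
independent $x_{j+1},\dots,x_k\sim\cD$. Since $V_0=A$, we have $\Phi_0=1$. Since
$\E[V_k]=\E[A\varphi^{\otimes k}]$, we have $\Phi_k\ge\beta^{2k}$. Let $j\ge1$ be
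minimal with $\Phi_j\ge\beta^{2j}$. Then $\Phi_j>0$ and
$\Phi_j\ge\beta^2\Phi_{j-1}$.

Let $Z$ consist of the pairs with $i<j$ and the points $x_{j+1},\dots,x_k$. Put
$v_Z(x)=V_{j-1}(x,x_{j+1},\dots,x_k)$. Given $Z$, the value $V_j$ is the average of
the $r$ independent variables $b_{j,t}\,v_Z(X_{j,t})$. Hence
\[
  \Phi_j=\Bigl(1-\frac1r\Bigr)\E_Z\Bigl[\bigl(\E_x[v_Z\varphi]\bigr)^2\Bigr]
  +\frac{\Phi_{j-1}}r,
  \qquad\text{where}\quad\Phi_{j-1}=\E_Z\E_x[v_Z^2].
\]
In particular $\Phi_{j-1}>0$, and
\[
  \E_Z\Bigl[\bigl(\E_x[v_Z\varphi]\bigr)^2\Bigr]
  \ge\Bigl(\beta^2-\frac1r\Bigr)\Phi_{j-1}\ge\frac{\beta^2}2\,\E_Z\E_x[v_Z^2].
\]
Values of $Z$ with $\E_x[v_Z^2]=0$ contribute nothing to either side. So we can fix
$Z$ such that $v=v_Z/\sqrt{\E_x[v_Z^2]}$ is defined and satisfies $\E[v^2]=1$ and
$|\E[v\varphi]|\ge\beta/\sqrt2$.

It remains to round $v$. For $\theta\ge0$, let
$U_\theta=\mathbf1[v>\theta]-\mathbf1[v<-\theta]$, so that
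$v=\int_0^\infty U_\theta\,d\theta$. Let $\tau=\max_\theta|\E[U_\theta\varphi]|$.
By Markov's inequality we also have
$|\E[U_\theta\varphi]|\le\Pr[|v|>\theta]\le\theta^{-2}$. Therefore
\[
  \frac\beta{\sqrt2}\le\int_0^\infty\min(\tau,\theta^{-2})\,d\theta=2\sqrt\tau,
\]
which gives $\tau\ge\beta^2/8$. The maximizing $U_\theta$ is the average of the two
$\{\pm1\}$-valued tests ``$v>\theta$'' and ``$v\ge-\theta$''. Let $T$ be the one
with larger correlation with $\varphi$.

Finally, $v(x)$ is a fixed positive multiple of a sum of $r^{j-1}$ signs. With $Z$
hardwired, each sign is computed from $x$ and $(t_1,\dots,t_{j-1})$ by a circuit of
size $\poly(n,s,k,r)$. The test $T$ compares this sum to a fixed integer of
$O(k\log r)$ bits, which takes one counting gate.
\end{proof}

\subsection{Construction of the Simulator}

By Lemma~\ref{lem:core}, a simulator that fools counting circuits on one sample has
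multiplicative error on many. We obtain one by the boosting argument of
\cite{TTV09}. As in the calibrated simulators of \cite{DT25}, we let one of the
tests depend on the simulator itself.

\begin{proof}[Proof of Theorem~\ref{thm:pp}]
Put $\beta=\eta/2$. Let $s_0=\poly(n,s,k,1/\eta)$ bound the size in
Lemma~\ref{lem:core} for every number of copies up to $k$. Let $\tau$ be the power
of $1/2$ in $(\eta^2/40,\eta^2/20]$.

Start with $h=0$. Call $T$ a \emph{test} if $T$ or $-T$ is either $\sgn(h)$ or a
$\{\pm1\}$-valued circuit of size $s_0$ with counting gates. While some test has
$\E[T(g-h)]>\tau$, replace $h$ by $h+\tau T$, truncated to $[-1,1]$. Truncation
only moves $h$ closer to $g$, so each step lowers $\E[(g-h)^2]$ by more than
$2\tau^2-\tau^2=\tau^2$. This quantity starts at most $1$, so there are at most
$1/\tau^2$ steps. The values of $h$ remain multiples of $\tau$, so each step adds
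$s_0+\poly(\log(1/\tau))$ to its size. At the end, $h$ and $\sgn(h)$ have size at
most $s'=\poly(n,s,k,1/\eta)$, and $|\E[T(g-h)]|\le\tau$ for every test $T$.

For part (i), suppose that $\cor_s((g-h)^{\otimes j})>\eta^j$ for some $j\le k$.
Then $\varphi=(g-h)/2$ has $\cor_s(\varphi^{\otimes j})>\beta^j$.
Lemma~\ref{lem:core} gives a test with
$|\E[T(g-h)]|\ge\beta^2/4=\eta^2/16>\tau$, a contradiction.

For part (ii), let $A$ have size $s$, and write $g=h+(g-h)$ in each coordinate:
\[
  \E[Ag^{\otimes k}]=\sum_{J\subseteq[k]}\ \E_{(x_i)_{i\notin J}}
  \Bigl[\,\prod_{i\notin J}h(x_i)\cdot
  \E_{(x_i)_{i\in J}}\Bigl[A(x)\prod_{i\in J}(g-h)(x_i)\Bigr]\Bigr].
\]
Fixing inputs does not increase the size of $A$. By part (i), the inner expectation
has absolute value at most $\eta^{|J|}$ for every fixing of the other coordinates.
Thus
\[
  |\E[Ag^{\otimes k}]|\le\sum_{J\subseteq[k]}(\E|h|)^{k-|J|}\eta^{|J|}
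  =(\E|h|+\eta)^k .
\]
Since $\sgn(h)$ is a test,
$\E|h|=\E[\sgn(h)h]\le\E[\sgn(h)g]+\tau\le\cor_{s'}(g)+\eta$. This gives the second
inequality.
\end{proof}

\end{document}
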